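# Strong factorization and toroidalization by weighted blow-ups

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero and in every dimension, we prove that a birational map between smooth proper varieties or orbifolds is a sequence of weighted blow-ups with smooth centers followed by a sequence of weighted blow-downs. We deduce this from a toroidalization theorem: every dominant rational map becomes a toroidal morphism after weighted blow-ups of its source and target. For arbitrary dominant rational maps between smooth projective toric varieties, in particular for all Cremona transformations, ordinary blow-ups suffice for toroidalization.

## 1. Introduction

We work over an algebraically closed field $\Bbbk$ of characteristic zero. An *orbifold* is a smooth separated Deligne–Mumford stack of finite type with generically trivial stabilizers. A *weighted blow-up* is a stack-theoretic regular weighted blow-up with smooth center [QR]. This includes root stacks along smooth divisors.

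Arena, Di Lorenzo, Inchiostro, Mathur, Obinna and Pernice [A+] give a criterion for recognizing a single weighted blow-down. Behind such criteria lie two classical problems: Hironaka's strong factorization problem [AKMW, Conj. 0.2.1] and the toroidalization conjecture [AMR, Conj. 0.2]. We prove weighted forms of both.

**Theorem A (strong factorization).** *Let $\varphi:X\dashrightarrow Y$ be a birational map of connected proper orbifolds, for example of smooth proper varieties. There are an orbifold $Z$ and sequences of weighted blow-ups $p:Z\to X$ and $q:Z\to Y$ with $\varphi=q\circ p^{-1}$.*

**Theorem B (toroidalization).** *Let $\varphi:X\dashrightarrow Y$ be a dominant rational map of connected proper orbifolds. There are sequences of weighted blow-ups $X'\to X$ and $Y'\to Y$, and simple normal crossings (snc) divisors on $X'$ and $Y'$, such that $X'\dashrightarrow Y'$ is a toroidal morphism. The sequences can be chosen admissible (§2) for given snc divisors on $X$ and $Y$.*

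**Theorem C (ordinary blow-ups).** *Let $X$ and $Y$ be smooth projective toric varieties and $\varphi:X\dashrightarrow Y$ any dominant rational map, not necessarily equivariant. Then $\varphi$ becomes a toroidal morphism after ordinary blow-ups of $X$ and $Y$ along smooth centers.*

### Previous results

Weak factorization, in which blow-ups and blow-downs may alternate, is due to Włodarczyk [W1] and Abramovich–Karu–Matsuki–Włodarczyk [AKMW]. Strong factorization is classical for surfaces. The preprint [O3] obtains it for projective threefolds by proving Oda's conjecture in dimension three. In higher dimensions it was known locally along a valuation (Cutkosky [C1], Karu [Ka]), and in weighted form for toric maps (Adiprasito–Pak [AP]).

Toroidalization is embedded resolution when $\dim Y=1$, and Cutkosky proved it for $\dim X\le3$ [C2, C3]. In higher dimensions it was known:

- with arbitrary modifications in place of blow-ups with smooth centers [AK, ATW2];
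- with local blow-ups [C1, BB];
- for morphisms that are already strongly prepared over a surface, or locally toroidal [CK, Ah].

To my knowledge, Theorems A–C are new in every dimension $\ge4$.

We do not prove unweighted strong factorization, or unweighted toroidalization for arbitrary varieties. Our centers may meet the locus where $\varphi$ is already an isomorphism.

### Method

We toroidalize $X\sqcup Y$ simultaneously over a base, adding one rational function $f$ at a time. First we make the relative logarithmic differential $df$ equal to a monomial times a nowhere vanishing form (§4). Then we construct a base of one more dimension (§5). The main new tool is a canonical weighted center attached to $df$.

Several ideas are borrowed. Treating one function at a time comes from local monomialization [C1, BB]. The invariant is modeled on weighted resolution of ideals [ATW1, M]. Modifying the base to monomialize differentially stable ideals comes from [ATW2]. The derivative-closed families in §5 are those of Thom's lemma, and §8 uses towers of curves as in [BP]. The route from toroidalization to strong factorization is proposed in [AMR].

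Besides standard facts, we use four theorems.

- **(R)** Given an orbifold with an snc divisor and a nowhere dense closed subset, there is a sequence of blow-ups, with smooth centers having normal crossings with the successive boundaries, after which the preimage of the subset lies in the boundary. Divisorial centers are allowed. This is Hironaka's principalization in its functorial form [W2], which applies to stacks.
- **(P)** If $A,A'$ are effective divisors supported on an snc divisor, the ideal $\mathcal O(-A)+\mathcal O(-A')$ becomes invertible after successive blow-ups of intersections of two boundary components [G]. The algorithm is combinatorial and applies to orbifolds.
- **(N)** Suppose a system of polynomial equations with coefficients in the algebraic power series ring $\Bbbk\langle \tau,\xi\rangle$ has a formal solution in which certain unknowns involve only the variables $\tau$. Then that solution can be approximated to any order by algebraic solutions with the same property [P; Ro, Thm. 5.8].
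- **(S)** Two triangulations, with rational vertices, of a geometric complex in $\mathbb R^n$ have a common iterated stellar subdivision with rational vertices [AP, Thm. 1.1].

## 2. Pairs and logarithmic centers

A *chart* is an affine scheme of finite type, étale over the orbifold in question. "Locally" means étale locally. Points are $\Bbbk$-points, and local rings are henselized. Pullbacks are omitted from the notation.

A *pair* is a proper orbifold $X$, possibly disconnected, with an snc divisor $\partial X$. Its *interior* is $X^\circ=X\setminus\partial X$, and $\Omega_X$ denotes its sheaf of **logarithmic** one-forms. A *base* is a pair that is a connected projective variety.

A *monomial* on a chart is a rational function invertible on the interior. Locally it is a unit times a Laurent monomial in the boundary coordinates, so its logarithmic differential lies in $\Omega_X$. Functions vanishing at $p$ have independent differentials in the fibre $\Omega_X(p)$ exactly when, together with the boundary coordinates, they are part of a coordinate system.

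A morphism of pairs $X\to B$ sends $X^\circ$ into $B^\circ$. It is *log smooth* if $\Omega_B\to\Omega_X$ is injective on every fibre. The cokernel $\Omega_{X/B}$ is then a vector bundle, and the morphism is *log étale* if this bundle is zero. Log smooth morphisms are toroidal; the local form is recalled in §3.

A *weighted center* is a globally defined sequence of ideals which, near its support, has the form
$$I_n=\Big(z^\alpha:\ \sum a_i\alpha_i\ge n\Big).$$
Here $z_1,\dots,z_c$, with $c\ge1$, are part of a coordinate system, and the $a_i$ are positive integers. Its blow-up $X'$ is the stack-theoretic Proj of $\bigoplus I_n$. It has charts $z_i=s^{a_i}z_i'$, in each of which one $z_i'$ equals $1$.

We use the following universal property [QR, Thm. 3.2.9]. A dominant map from a connected orbifold $T$ lifts to $X'$ if $T$ has an effective divisor over the center, with local equation $s$, such that the $z_i/s^{a_i}$ are regular and have no common zero.

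The blow-up is *admissible* if the coordinates can be chosen so that $\partial X$ is a union of coordinate hyperplanes. We then let $\partial X'$ be the preimage of the union of $\partial X$ and the center. This makes $X'$ a pair, with $X'^\circ$ open in $X^\circ$. The charts give
$$\Omega_{X'}=\Omega_X+\sum_{z_i\text{ not a boundary coordinate}}\mathcal O\cdot s^{-a_i}dz_i. \tag{2.1}$$

An admissible blow-up is *ordinary* if all weights are $1$, and *toric* if all $z_i$ are boundary coordinates. Toric blow-ups are log étale. Adding a smooth transverse divisor to the boundary is an ordinary blow-up. A *sequence* is a finite sequence of admissible blow-ups.

**Lemma 2.1.** *Given finitely many monomials on charts, there is an ordinary toric sequence after which, at every point, each of them is regular or has a regular inverse. In particular, an ideal locally generated by monomials can be made invertible by such a sequence.*

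*Proof.* Locally, the divisors of the monomials are restrictions of finitely many global boundary divisors $A-A'$, with $A,A'$ effective. Apply (P) to each. ∎

A *filtration* is a decreasing family of ideals $(J^t)_{t\in\mathbb Q}$ with $J^t=\mathcal O$ for $t\le0$ and $J^tJ^{t'}\subset J^{t+t'}$. It is *generated* by given functions in given positive degrees if each $J^t$ is generated by their products of total degree $\ge t$. Its *support* $V(J)$ is their common zero locus.

A *log center* is a filtration with nowhere dense support, trivial outside its support, with the following local description. The support is covered by finitely many charts, on each of which $J$ is generated by:

- functions $x_1,\dots,x_k$ in degrees $w_1,\dots,w_k$, whose differentials are independent in $\Omega_X$ along $V(J)$;
- regular monomials $n_1,\dots,n_r$ in degrees $t_1,\dots,t_r$.

We allow $k=0$ or $r=0$.

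**Lemma 2.2.** *Let $J$ be a log center with such charts and generators, all degrees lying in $\frac1N\mathbb Z$. There are a sequence $X'\to X$ and an effective boundary divisor on $X'$, divisible by $N$ and supported over $V(J)$, whose local equation $e$ satisfies the following over each chart.*

1. *The functions $x_i/e^{w_i}$ and $n_j/e^{t_j}$ are regular and have no common zero.*
2. $\Omega_{X'}=\Omega_X+\sum_i\mathcal O\cdot e^{-w_i}dx_i$.

*Over $X\setminus V(J)$ we have $\Omega_{X'}=\Omega_X$. If $N=1$ and all degrees are $1$, the sequence can be taken ordinary.*

*Proof.* By Lemma 2.1, assume that at each point the $\mathbb Q$-divisors $\operatorname{div}(n_j)/t_j$ are totally ordered.

Let $D$ be a boundary component, with local equation $u$. On $V(J)\cap D$ put
$$b=\min_j\ \operatorname{ord}_D(n_j)/t_j,$$
with $b=\infty$ if $r=0$. Restricting to $\{x=0\}$ shows that any monomial in $J^t$ is divisible by a product of the $n_j$ of total degree $\ge t$. So $b$ is the infimum of $\operatorname{ord}_D(n)/t$ over all $t>0$ and all monomials $n\in J^t$. It is therefore independent of the generators, and it is locally constant.

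Let $Z$ be a connected component of $V(J)\cap D$ with $0<b<\infty$. Locally $Z=\{x=u=0\}$. Choose a rational $\beta$ with $0<\beta\le b$. Near $Z$, the filtration generated by $J$ and by $u$ in degree $1/\beta$ is globally defined, and it is generated by the $x_i$ and $u$ alone. For a multiple $N'$ of $N$ with $N'/\beta\in\mathbb Z$, it defines an admissible center with weights $N'w_i$ and $N'/\beta$.

Blow up this center and put $e=s^{N'}$. Replace $J$ by the filtration generated by the ideals $e^{-t}J^t$ in degrees $t\in\frac1N\mathbb Z_{>0}$. This is a log center with generators $x_i/e^{w_i}$ and $n_j/e^{t_j}$.

At a point of its support on the exceptional divisor, $u/e^{1/\beta}$ is a unit. So the strict transform of $D$ misses this point, and the exceptional divisor has invariant $N'(b/\beta-1)$ there. The other boundary components keep their invariants.

In general take $\beta=b$. In the ordinary case $b$ is an integer; take $\beta=N'=1$ and repeat on the exceptional divisor, $b$ times in all.

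After treating each $D$ in turn, all invariants are $0$ or $\infty$. If $r>0$ at a point of the support, the total ordering would force some $n_j$ to be a unit there, which is impossible. So near its support $J$ is generated by the $x_i$ alone. Blow it up with weights $Nw_i$ and $e=s^N$. The support becomes empty.

Taking the product of all the $e$'s gives (1). Statement (2) follows from (2.1) and the identity
$$e^{-w}dx=d(x/e^w)+w\,(x/e^w)\,d\log e. \tag{2.2}$$
∎

**Lemma 2.3 (base change).** *Let $X\to B$ be log smooth and $B'\to B$ an ordinary sequence. There is an ordinary sequence $X'\to X$ such that $X'\to B'$ is a log smooth morphism and $\Omega_{X'/B'}$ is the pullback of $\Omega_{X/B}$.*

*Proof.* Consider one blow-up. Its center is generated by non-boundary coordinates $z_i$ and some boundary coordinates. By log smoothness, the powers of its ideal pull back to a log center with all degrees $1$. Lemma 2.2 and the universal property give $X'\to B'$.

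Extend the $dz_i$ to a basis of $\Omega_B$, and then to a basis of $\Omega_X$. Bases of $\Omega_{B'}$ and $\Omega_{X'}$ are obtained by replacing each $dz_i$ with $e^{-1}dz_i$. ∎

By (R) and Lemma 2.3, a base change lets us shrink $B^\circ$ into any given dense open set.

## 3. Relative constants

Let $X\to B$ be log smooth, with $B$ a connected variety with function field $K$. Properness plays no role in this section. Let $F$ be the dual of $\Omega_{X/B}$. It is a sheaf of derivations closed under brackets, and $Dn\in n\mathcal O$ for every $D\in F$ and every monomial $n$.

**Local form.** Let $u_1,\dots,u_s$ be the boundary coordinates at $p\in X$. Let $(t_1,\dots,t_l,z)$ be coordinates at the image of $p$, the $t_i$ defining $\partial B$. Write $t_i=u^{A_i}\varepsilon_i$ with $\varepsilon_i$ a unit.

Order the $t_i$ so that $A_1,\dots,A_\rho$ is a basis of the span $L\subset\mathbb Q^s$ of all the $A_i$. Units have roots, so after rescaling the $u_j$ by units we have $\varepsilon_1=\dots=\varepsilon_\rho=1$.

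Let $y$ consist of the $z$'s and the functions $\varepsilon_i-\varepsilon_i(p)$ for $i>\rho$. The forms $d\log u^{A_i}$ for $i\le\rho$, together with the $dy$, are a basis of the pullback of $\Omega_B$. By log smoothness, $(u,y)$ extends to a coordinate system $(u,y,x)$. Then
$$F=\Big\langle\ \partial/\partial x_i,\quad \sum_j\lambda_ju_j\,\partial/\partial u_j\ \ (\lambda\perp L)\ \Big\rangle. \tag{3.1}$$

Call a rational function on a connected chart a *constant* if $F$ kills it. Equivalently, it is algebraic over $K$. Its minimal polynomial shows that a nonzero constant is invertible over a dense open subset of $B$. Thus **a nonzero constant becomes a monomial after a suitable base change**.

**Lemma 3.1.**

1. *An ideal $I$ with $F(I)\subset I$ is locally generated by products of a monomial and a constant.*
2. *Let $f$ be regular on the interior, and let $m$ be a monomial with $df\in m\,\Omega_{X/B}$. Then locally there is a constant $c$ such that $(f-c)/m$ is regular.*

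*Proof.* Let $R=\Bbbk\langle u,y,x\rangle$ be the local ring and $\widehat R$ its completion. Call a series *pure* if it does not involve $x$ and all its $u$-exponents lie in one class modulo $L$. By (3.1), a pure element of $R$ is a monomial times a constant.

We first prove an approximation statement. Let $h\in R$, let $I=(h_1,\dots,h_b)\subset R$, and let $\hat g$ be pure with $\hat g-h\in I\widehat R$. We claim that $\hat g$ can be approximated to any order by pure elements $g\in R$ of the same class with $g-h\in I$.

Let $\mu_1,\dots,\mu_a$ be nonzero generators of the monoid $L\cap\mathbb N^s$. Let $\alpha_1,\alpha_2,\dots$ be the finitely many minimal elements of $\mathbb N^s$ in the class of $\hat g$. Then
$$\hat g=\sum u^{\alpha_i}\hat C_i(u^{\mu},y),\qquad \hat C_i\in\Bbbk[[\tau_1,\dots,\tau_a,y]].$$
Hence the equation
$$\sum u^{\alpha_i}C_i=h+\sum G_jh_j+\sum G'_\nu\,(\tau_\nu-u^{\mu_\nu})$$
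has a formal solution in which the $C_i$ involve only $(\tau,y)$. Apply (N) and substitute $\tau=u^\mu$. This proves the claim.

(1) The ideal $I\widehat R$ is closed and stable under (3.1). By Taylor's formula it contains the coefficients of the powers of $x$ in each of its elements. The remaining derivations in (3.1) act diagonally modulo each power of the maximal ideal, so it also contains the pure components of these coefficients.

Thus $I\widehat R$ has finitely many pure generators. Approximate them using the claim with $h=0$. By Artin–Rees and Nakayama, sufficiently close approximations generate $I$.

(2) Choose $\gamma$ such that $u^\gamma f$ and $u^\gamma m$ are regular. By (3.1), every term of the expansion of $f$ that involves $x$, or whose $u$-exponent is not in $L$, is divisible by $m$. Let $\hat c$ be the sum of the other terms. Apply the claim to $\hat g=u^\gamma\hat c$, $h=u^\gamma f$ and $I=(u^\gamma m)$, and put $c=u^{-\gamma}g$. ∎

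## 4. Making a differential monomial

Let $X\to B$ be log smooth, with $B$ a base, and let $f$ be regular on $X^\circ$. A *scale* for $f$ is a divisor supported on $\partial X$, not necessarily effective, whose local equation $m$ satisfies $df\in m\,\Omega_{X/B}$. Scales always exist.

A point is *bad* if $df/m$ vanishes there. We call $f$ *good over $B$* if it has a scale with no bad points. Base changes and toric sequences preserve goodness.

**Proposition 4.1.** *Suppose $f$ is transcendental over $\Bbbk(B)$ on each component of $X$. There are an ordinary sequence $B'\to B$ and a sequence $X'\to X$ such that $X'\to B'$ is log smooth and $f$ is good over $B'$.*

We may treat the components of $X$ one at a time, base changing the others. So assume $X$ is connected. Write $\Omega=\Omega_{X/B}$, let $d$ be its rank, and fix a scale. Weight vectors in $\mathbb Q^d$ are ordered lexicographically.

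### 4.1. Contact flags

Let $U$ be a connected chart on which the scale has equation $m$. Consider the following data:

- functions $x_1,\dots,x_k$, where $0\le k\le d$;
- a basis $\theta_1,\dots,\theta_d$ of $\Omega$ with $\theta_i=dx_i$ for $i\le k$;
- rational numbers $1>w_1\ge\dots\ge w_k>0$.

Put $w_j=0$ for $j>k$ and $w=(w_1,\dots,w_d)$. For $1\le j\le k+1$ put
$$F_j=\{D\in F(U):\ Dx_1=\dots=Dx_{j-1}=0\}.$$

A *word* is a **nonempty** composite $P=D_1\cdots D_n$ in which each letter carries a label $j$ and belongs to $F_j$. Its *weight* $|P|$ is the sum of the $w_j$ over its labels. The function
$$[P]=Pf/m$$
is regular.

The data form a *contact flag* if, for each $i\le k$, we have $x_i=[P_i]$ for some word $P_i$ with labels $\le i$ and weight $1-w_i$.

The *filtration of the flag*, $J$, is generated by the functions $[P]$ in degree $1-|P|$, for all words with $|P|<1$. Only finitely many degrees occur, so $J$ is finitely generated. By the Leibniz rule, $J$ is compatible with shrinking $U$, and
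$$x_i\in J^{w_i},\qquad DJ^t\subset J^{t-w_j},\qquad Df\in mJ^{1-w_j}\quad(D\in F_j). \tag{4.1}$$

The flag is *centered at $p$* if $p\in V(J)$. Then $p$ is bad, since one-letter words have weight less than $1$.

**Lemma 4.2.** *Every bad point $p$ has a contact flag centered at it.*

*Proof.* We construct contact flags of increasing length $k$ near $p$ such that
$$[P](p)=0\quad\text{for every word with labels}\le k\text{ and }|P|<1. \tag{4.2}$$
For $k=0$ there is nothing to check.

Suppose the current flag is not centered at $p$. Let $\ell(P)$ be the number of letters of $P$ labelled $k+1$. The words with $|P|<1$ and $[P](p)\ne0$ all have $\ell(P)\ge1$. Choose one that maximizes
$$\sigma=(1-|P|)/\ell(P).$$
The maximum exists because $|P|$ takes finitely many values below $1$.

If $k=0$, then $\ell(P)\ge2$ because $p$ is bad, so $\sigma\le\frac12$. If $k\ge1$, relabel the letters labelled $k+1$ by $k$. Then (4.2) gives $|P|+\ell(P)w_k\ge1$, so $\sigma\le w_k$.

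Now assign weight $w_{k+1}=\sigma$ to the label $k+1$. By maximality, (4.2) holds for labels $\le k+1$, and $P$ has weight $1$.

Since $[F_i,F_j]\subset F_{\min(i,j)}$, exchanging adjacent letters changes $P$ by a word of smaller weight. This does not change $[P](p)$. So we may assume $P=DP'$ with $D$ labelled $k+1$. The word $P'$ is nonempty because $\sigma<1$.

Put $x_{k+1}=[P']$. It vanishes at $p$, and $Dx_{k+1}(p)=[P](p)\ne0$. Since $D$ kills $x_1,\dots,x_k$, the forms $dx_1,\dots,dx_{k+1}$ are independent at $p$. After shrinking $U$, we obtain a longer flag satisfying (4.2). The length is at most $d$, so the process stops. ∎

### 4.2. The comparison lemma

A *test* at a point $q$ consists of:

- a filtration $I$ of $\mathcal O_q$ with $I^t\subset\mathfrak m_q$ for $t>0$;
- a basis $\eta_1,\dots,\eta_d$ of $\Omega_q$;
- rational weights $v_1\ge\dots\ge v_d\ge0$.

With $\Omega^t=\sum_lI^{t-v_l}\eta_l$, we require
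$$dI^t\subset\Omega^t\ \text{ for all }t,\qquad df\in m\,\Omega^1.$$
Here the superscript is a filtration index, not an exterior degree. By (4.1), a contact flag centered at $q$ gives a test at $q$.

The next lemma yields uniqueness of the center, semicontinuity, and improvement under blowing up.

**Lemma 4.3.** *Fix a contact flag on $U$ with weights $w$. Let $X'\to B'$ be log smooth and obtained from $X\to B$ by sequences on source and target. Let $q$ be a point of a chart of $X'$ over $U$.*

*Let $e$ be a regular monomial at $q$, with a root chosen so that all $e^{w_i}$ are defined. Suppose the forms $e^{-w_l}\theta_l$ are a basis of $\Omega_{X'/B'}$ at $q$.*

*If $(I,\eta,v)$ is a test at $q$ for the scale $me$, and $v\le w$, then $v=w$ and*
$$[P]\in e^{1-|P|}I^{1-|P|}\quad\text{for every word }P. \tag{4.3}$$

*Proof.* We proceed by induction on $i=1,\dots,k+1$, assuming that
$$v_l=w_l,\qquad \eta_l=e^{-w_l}dx_l\qquad(l<i).$$
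Then $v_i\le w_i$, where we put $v_{d+1}=0$.

Let $D\in F_j$ with $j\le i$, and put $D'=e^{w_j}D$. Its pairing with $e^{-w_l}\theta_l$ is zero for $l<j$ and regular for $l\ge j$. So $D'$ is a regular relative logarithmic derivation at $q$. It kills $\eta_1,\dots,\eta_{j-1}$, and the other $\eta_l$ have weight at most $w_j$. Hence
$$D'I^t\subset I^{t-w_j},\qquad D'f\in me\,I^{1-w_j}.$$
Since $me^t$ is a monomial, it follows that
$$Df\in me^{1-w_j}I^{1-w_j},\qquad D(me^tI^t)\subset me^{t-w_j}I^{t-w_j}.$$
Therefore (4.3) holds for all words with labels $\le i$. If $i=k+1$, then also $v_{k+1}=0$, and we are done.

If $i\le k$, apply (4.3) to $P_i$. It gives $x_i/e^{w_i}\in I^{w_i}$. By (2.2), the form $\theta=e^{-w_i}dx_i$ lies in $\Omega^{w_i}$. Write
$$\theta=\sum h_l\eta_l,\qquad h_l\in I^{w_i-v_l}.$$
At $q$, the form $\theta$ is independent of $\eta_1,\dots,\eta_{i-1}$. So some $h_l$ with $l\ge i$ is a unit. This forces
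$$w_i\le v_l\le v_i\le w_i.$$
Replace $\eta_l$ by $\theta$ and exchange positions $i$ and $l$. The modules $\Omega^t$ do not change, so we still have a test. The induction continues. ∎

Take $X'=X$ and $e=1$. Two flags centered at $p$ then have the same weights, and each of their filtrations at $p$ contains the other. So the weight vector $w(p)$ and the filtration $J_p$ depend only on $p$ and the scale.

Likewise, for a flag on $U$ with weights $w$ and any bad point $q\in U$,
$$w(q)\ge w,\quad\text{with equality if and only if }q\in V(J). \tag{4.4}$$

### 4.3. Proof of Proposition 4.1

Suppose there are bad points. Cover the bad locus by finitely many charts given by Lemma 4.2, and let $w$ be the least of their weight vectors.

By (4.4), $w$ is the minimum of $w(p)$ over the bad points, and the locus $Z$ where it is attained is closed. By uniqueness, the filtrations of the flags of weight $w$ glue to a filtration $J$ on $X$ with support $Z$. This support is nowhere dense because $df\ne0$.

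**Step 1: after a base change, $J$ is a log center.** On the chart of a flag of weight $w$, let $D_1,\dots,D_d$ be the basis dual to $\theta$. Temporarily add $\{x_1\cdots x_k=0\}$ to the boundary. The chart remains log smooth over $B$. Its relative logarithmic derivations are generated by the $x_iD_i$ for $i\le k$ and the $D_l$ for $l>k$. By (4.1), these preserve every $J^t$.

Apply Lemma 3.1(1), at the points of $Z$, to finitely many $J^t$ that generate $J$. Finitely many charts and constants suffice. Make a base change after which all the nonzero constants are monomials.

Now return to the unenlarged boundary. The pullback of $J$ is generated by elements $x^\alpha n\in J^t$, with $n$ a regular monomial. It still satisfies $D_iJ^t\subset J^{t-w_i}$.

At a point of its support, all $x_i$ vanish, so $D^\alpha(x^\alpha n)$ is a unit times $n$. Hence $n\in J^{t-w\cdot\alpha}$. Thus the pullback of $J$ is generated by the $x_i$ in degrees $w_i$ and by regular monomials. It is a log center.

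**Step 2: blow up.** Apply Lemma 2.2 to this log center, with $N$ clearing the denominators of the $w_i$. Call the result $X'\to B'$.

The $dx_i$ are independent in the relative cotangent bundle. So Lemma 2.2(2) shows that $X'\to B'$ is log smooth, and that over $Z$ the forms $e^{-w_l}\theta_l$ are a basis of $\Omega_{X'/B'}$.

By Lemma 2.2(1), $e^t$ divides $J^t$ for $t\in\frac1N\mathbb Z_{>0}$. Together with (4.1), this shows that $me$ is a scale on $X'$.

**Step 3: the invariant improves.** Let $q\in X'$ be bad for the scale $me$, with image $p\in X$. We claim that $w(q)>w$.

If $p\notin Z$, then $e$ is a unit at $q$ and the relative cotangent bundle is unchanged. So $p$ is bad, and Lemma 4.3 with $e=1$ gives $w(q)\ge w(p)>w$.

Suppose $p\in Z$ and $w(q)\le w$. Apply Lemma 4.3 to the test given by a flag centered at $q$. By (4.3), every function $[P]/e^{1-|P|}$ with $|P|<1$ vanishes at $q$. Hence $e^{-t}J^t$ vanishes at $q$ for all $t\in\frac1N\mathbb Z_{>0}$. This contradicts Lemma 2.2(1).

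**Step 4: termination.** Each repetition strictly increases the minimal weight vector. In a contact flag, $w_i$ is either $0$ or of the form $(1-a)/\ell$. Here $\ell$ is a positive integer, and $a<1$ is a nonnegative integral combination of $w_1,\dots,w_{i-1}$.

For fixed $w_1,\dots,w_{i-1}$ there are finitely many such $a$, so the possible values of $w_i$ contain no infinite strictly increasing sequence. In an increasing sequence of weight vectors, the coordinates therefore stabilize one after another. So the process ends, with no bad points. ∎

## 5. Enlarging the base

**Proposition 5.1.** *Let $\pi:X\to B$ be log smooth, with $B$ a base, and let $f$ be good over $B$. Put $K=\Bbbk(B)$ and fix $0\ne\Phi\in K[z]$. There is a dense open $W\subset B$ with the following property.*

*For every ordinary sequence $B'\to B$ with $B'^\circ\subset W$, there are an ordinary sequence $X'\to X$, a base $C$, and log smooth morphisms*
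$$X'\to C\to B'.$$
*Here $C^\circ$ is an open subset of $B'^\circ\times\mathbb A^1_z$ on which $\Phi$ is invertible. The maps are induced by $(\pi,f)$ and by the projection.*

*Proof.* Write $df=m\omega$, with $\omega$ nowhere zero. By Lemma 3.1(2), cover $X$ by finitely many connected charts, each with a constant $c$ such that $(f-c)/m$ is regular.

Choose a finite set $\mathcal P$ of monic irreducible polynomials in $K[z]$ that:

- contains $z$, the minimal polynomials of these constants, and the irreducible factors of $\Phi$;
- contains the irreducible factors of all nonzero derivatives, of every order, of its members.

This is possible because differentiation lowers degrees.

Choose $W$ on which the coefficients of all members of $\mathcal P$ are regular, and on which the resultants of distinct members and the leading coefficient of $\Phi$ are invertible. Make the given base change and write $B$ for $B'$. If $c$ is a root of a member of $\mathcal P$ on a connected chart, then
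$$P(c)\text{ is zero or a monomial, for every }P\in\mathcal P. \tag{5.1}$$

Give $B\times\mathbb P^1$ the boundary $(\partial B\times\mathbb P^1)\cup(B\times\infty)$. Put
$$T=X\sqcup(B\times\mathbb P^1),$$
and let $f=z$ on the second summand. The following property holds.

> $(*)$ The map $T\to B$ is log smooth, and $df=m\omega$ with $m$ a monomial and $\omega$ nowhere zero. Near each point there is a root $c$ of a member of $\mathcal P$ such that $(f-c)/m$ is regular.

On $B\times\mathbb P^1$ take $c=0$, with $m=1$ away from infinity and $m=z$ near infinity.

**Step 1: make every $P(f)$ a monomial, preserving $(*)$.** We treat the members $P\in\mathcal P$ in order of increasing degree.

By induction, $P^{(j)}(f)$ is a monomial for $1\le j\le\deg P$. The forms
$$d\log P^{(j)}(f)=\frac{mP^{(j+1)}(f)}{P^{(j)}(f)}\,\omega$$
are regular and $\omega$ is nowhere zero, so the displayed fractions are regular. Taylor's formula now gives
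$$\frac{P(f+m\xi)}{mP'(f)}=h+\xi+a_2\xi^2+a_3\xi^3+\cdots,\qquad h=\frac{P(f)}{mP'(f)}, \tag{5.2}$$
a polynomial in $\xi$ whose coefficients $a_j$ are regular.

Substitute $\xi=(c-f)/m$. This shows that $h$ differs by a regular function from $P(c)/(mP'(f))$, which is zero or a monomial by (5.1). Apply Lemma 2.1 to these monomials. Afterwards, at every point, $h$ is either regular or a monomial.

From $dP(f)=mP'(f)\,\omega$ we get
$$\omega=dh+h\,d\log(mP'(f)). \tag{5.3}$$
So at a point $p$ where $h$ is regular and vanishes, $dh(p)=\omega(p)\ne0$. Consequently the closure $H$ of $\{P(f)=0\}\cap T^\circ$ is a smooth divisor transverse to the boundary, with local equation $h$.

Add $H$ to the boundary. Then $P(f)$ is a monomial. Along $H$, the basis element $dh$ is replaced by $d\log h$. So $T\to B$ remains log smooth, and by (5.3) $df/(mh)$ is nowhere zero there.

It remains to check the last part of $(*)$ along $H$. At $p\in H$, the polynomial (5.2) has the simple root $\xi=0$. By Hensel's lemma it has a root $\xi\in\mathfrak m_p$, and this root is a unit times $h$. Then $c'=f+m\xi$ is a root of $P$, and $(f-c')/(mh)$ is regular. So $(*)$ is preserved.

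**Step 2: map to the new base.** Write the resulting pair as $X'\sqcup C$. The interior $C^\circ$ is the complement in $B^\circ\times\mathbb A^1$ of the zeros of the members of $\mathcal P$. The map $(\pi,f)$ sends $X'^\circ$ into $C^\circ$.

Since $z\in\mathcal P$, the function $f$ is a monomial. By Lemma 2.1 we may assume that $X'\to B\times\mathbb P^1$ is a morphism.

Apart from enlarging its boundary, we obtained $C$ from $B\times\mathbb P^1$ only by ordinary toric blow-ups. Their ideals are locally generated by functions invertible on $C^\circ$, so they pull back to ideals generated by monomials. Applying Lemma 2.1 successively makes $X'\to C$ a morphism. These toric sequences preserve $(*)$.

Finally, let $p\in X'$, and let $c$ be a root of $Q\in\mathcal P$ as in $(*)$. Formula (5.2) applies to $Q$. Since $Q(c)=0$, it shows that $h=Q(f)/(mQ'(f))$ is regular. We have
$$\omega=h\,d\log Q(f),$$
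so $d\log Q(f)$ is nonzero at $p$.

This form is the pullback of the section $d\log Q(z)$ of the line bundle $\Omega_{C/B}$. Hence $\Omega_{C/B}\to\Omega_{X'/B}$ is injective on every fibre. Both $X'$ and $C$ are log smooth over $B$, so $X'\to C$ is log smooth. ∎

## 6. Proof of Theorem B

A proper étale birational morphism of orbifolds is an isomorphism. Indeed, its relative inertia is finite, étale and generically trivial, hence trivial. So the morphism is representable, and therefore finite étale of degree one.

**Lemma 6.1.** *Let $X,Y$ be connected pairs and $B$ a base. Suppose $X\to B$ is log smooth, $Y\to B$ is log étale, and $\varphi:X\dashrightarrow Y$ is a dominant rational map over $B$. After a toric sequence $X'\to X$, the map $\varphi$ is a log smooth morphism. If $X$ and $Y$ are varieties, the sequence can be taken ordinary.*

*Proof.* Apply the local form of §3 to $Y\to B$. Here $\rho=s$ and there are no coordinates $x$. In particular, $Y^\circ$ is the preimage of $B^\circ$.

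The local form also covers $Y$ by finitely many charts étale over schemes
$$U\times_{\mathbb A^l}V,\qquad V=\mathbb A^s\times\mathbb G_m^{l-s}.$$
Here $U$ is a chart of $B$ with boundary coordinates $t:U\to\mathbb A^l$, and $V$ has coordinates $u_j,\varepsilon_i$. The map $V\to\mathbb A^l$ is monomial and is an isogeny on tori.

Choose $N$ such that the $N$-th powers of the coordinates of every $V$ are Laurent monomials in $t$. Apply Lemma 2.1 to their pullbacks to $X$. Then take the root stack of order $N$ along every boundary component, and call the result $X'$.

Locally over $X'\times_BU$, the covering $X'^\circ\times_{\mathbb A^l}V$ is now a disjoint union of graphs of maps $X'^\circ\to V$. The coordinates of these maps extend to morphisms $X'\to\mathbb P^1$. So the closure of each graph in $X'\times V$ maps isomorphically onto an open subset of $X'$.

It follows that the normalization of the closure of $X'^\circ\times_BY$ in $X'\times_BY$ is étale over $X'$. It is also proper over $X'$. Its component containing the generic graph of $\varphi$ is birational to $X'$, hence isomorphic to $X'$. Thus $\varphi$ is a morphism of pairs. It is log smooth because $\Omega_Y$ is the pullback of $\Omega_B$.

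If $X$ and $Y$ are varieties, this morphism factors through the coarse space of $X'$. That space is the variety we had before taking roots. ∎

*Proof of Theorem B.* Regard $X$ and $Y$ as pairs with the given, possibly empty, boundaries. Choose a transcendence basis $f_1,\dots,f_n$ of $\Bbbk(Y)\subset\Bbbk(X)$, and view the $f_i$ as rational functions on $T=X\sqcup Y$. By (R), assume they are regular on $T^\circ$.

Start with $B_0=\operatorname{Spec}\Bbbk$. Suppose $T\to B_i$ is log smooth, where $B_i$ is a base with function field $\Bbbk(f_1,\dots,f_i)$. Apply Proposition 4.1 to $f_{i+1}$. Then apply Proposition 5.1, choosing $B'$ by (R). After a sequence on $T$, we obtain a log smooth morphism $T\to B_{i+1}$.

In the end $X\to B_n$ is log smooth. The map $Y\to B_n$ is log smooth of relative dimension zero, hence log étale. Lemma 6.1 finishes the proof. ∎

Discarding the boundary components of $X'$ not contained in $\varphi^{-1}(\partial Y')$ preserves log smoothness. So the result also holds with the convention $\partial X'=\varphi^{-1}(\partial Y')$.

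## 7. Proof of Theorem A

By Theorem B, we may assume that $\varphi:X\to Y$ is a birational log étale morphism of pairs.

A *stratum* is a connected component of a nonempty intersection of boundary components. Blow up the strict transforms of the strata of $Y$ in order of increasing dimension, and apply Lemma 2.3. After this barycentric subdivision, every intersection of the components $D_1,\dots,D_n$ of $\partial Y$ is connected or empty.

**The fans.** Let $T\to Y$ be any birational log étale morphism of pairs. Let $S$ be a component of an intersection $E_1\cap\dots\cap E_c$ of boundary components of $T$. For $a\in\mathbb Q^c_{>0}$, let $v_{S,a}$ be the monomial valuation at the generic point of $S$ with value $a_j$ on $E_j$. Distinct $(S,a)$ give distinct valuations.

These are exactly the positive rational multiples of the divisorial valuations of log discrepancy zero for $(T,\partial T)$. This standard fact about snc pairs is étale local, so it holds for orbifolds. Since $K_T+\partial T$ is the pullback of $K_Y+\partial Y$, the pairs $T$ and $Y$ have the same monomial valuations.

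The map
$$v\longmapsto(v(D_1),\dots,v(D_n))$$
identifies these valuations with the nonzero rational points of a fan $\Sigma_Y$ made of faces of $\mathbb R^n_{\ge0}$.

For a boundary component $E$ of $T$, let $v_E$ be the image of $\operatorname{ord}_E$. Then $v_{S,a}$ maps to $\sum a_jv_{E_j}$. By bijectivity, the cones attached to the strata of $T$ are simplicial, have disjoint relative interiors, and cover $|\Sigma_Y|$. Together with the zero cone they are closed under taking faces. So they form a rational simplicial fan $\Sigma_T$ with support $|\Sigma_Y|$.

The charts of a weighted blow-up show that the toric blow-up of $S$ with integer weights $a$ induces the stellar subdivision of $\Sigma_T$ at $\sum a_jv_{E_j}$. This is the vector attached to the exceptional divisor. In particular, the root stack of order $a$ along $E$ replaces $v_E$ by $av_E$.

**A common subdivision.** Intersect $\Sigma_X$ and $\Sigma_Y$ with the hyperplane where the coordinates sum to $1$, and apply (S). We obtain toric sequences $X_1\to X$ and $Y_1\to Y$ with $\Sigma_{X_1}=\Sigma_{Y_1}$. After further root stacks, the vectors on corresponding rays also agree.

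The boundary components of $X_1$ and $Y_1$ now correspond bijectively. Corresponding components define the same valuation. A collection of components has a common point on $X_1$ if and only if it does on $Y_1$.

**The two orbifolds agree.** We lift $X_1\to Y$ through the sequence $Y_1\to Y$, one step at a time. Suppose it has been lifted to an intermediate stage $Y'$. Let the next center be $D_1'\cap\dots\cap D_c'$, with weights $a_j$.

Let $G$ be the pullback to $Y_1$ of its exceptional divisor. On $Y_1$, the divisors $D_j'-a_jG$ are effective and have no common point. These conditions involve only the valuations of the boundary components and their incidences. So they also hold on $X_1$, for the divisor corresponding to $G$. The universal property gives the next lift.

We obtain a birational log étale morphism $X_1\to Y_1$ under which $\partial Y_1$ pulls back to the reduced divisor $\partial X_1$. Hence $K_{Y_1}$ pulls back to $K_{X_1}$, and the morphism is étale. It is proper and birational, so it is an isomorphism. Take $Z=X_1\cong Y_1$. ∎

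## 8. Proof of Theorem C

For varieties, the proof of Theorem B needs nontrivial weights only in Proposition 4.1. We now bypass that proposition. In this section all orbifolds are projective varieties and all sequences are ordinary.

A *tower* on $(z_1,\dots,z_n)$ is a chain of log smooth morphisms of bases
$$B_n\to B_{n-1}\to\dots\to B_0=\operatorname{Spec}\Bbbk,$$
where $B_j^\circ$ is open in $\operatorname{Spec}\Bbbk[z_1,\dots,z_j]$ and the maps extend the projections.

The function $z_j$ is good over $B_{j-1}$, because $dz_j$ generates the line bundle $\Omega_{B_j/B_{j-1}}$ on the interior. By Lemma 2.3, a sequence on one level can be propagated to all higher levels.

**Lemma 8.1.** *After sequences on its levels, a tower can be replaced by a tower on the same coordinates whose top interior lies in a given dense open set.*

*Proof.* Induct on $n$. Choose a nonzero polynomial $\Phi$ vanishing on the complement of the open set in $\mathbb A^n$. Apply Proposition 5.1 to $B_n\to B_{n-1}$ and $z_n$, using the induction hypothesis to choose the sequence on $B_{n-1}$. ∎

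Call an ordered transcendence basis $z$ of $\Bbbk(X)$ *reachable* if, after a sequence on $X$, it defines a log étale morphism from $X$ to the top of a tower on $z$.

**Proposition 8.2.** *If one transcendence basis is reachable, then all are.*

*Proof.* By the exchange property, it suffices to treat two operations.

*Replacing the last element.* Suppose $X\to B_n$ is log étale and $(z_1,\dots,z_{n-1},f)$ is another transcendence basis. Since $X\to B_n$ is generically finite, Lemmas 8.1 and 2.3 let us shrink $X^\circ$ until $f$ is regular on it and $df$ generates the line bundle $\Omega_{X/B_{n-1}}$ there. Then $f$ is good over $B_{n-1}$. Proposition 5.1, with $B'$ chosen by Lemma 8.1, gives the required tower.

*Exchanging $z_j$ and $z_{j+1}$.* Put $S=B_{j+1}$ and $f=z_{j+1}$. Since $f$ is good over $B_j$, Lemma 3.1(2) gives finitely many charts on which
$$f=c+mg.$$
Here $g$ is regular, $c$ is algebraic over $\Bbbk(B_j)$, and $df/m$ generates $\Omega_{S/B_j}$. In $\Omega_{S/B_{j-1}}$ we have
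$$df=c'\,dz_j+m\theta,\qquad \theta=dg+g\,d\log m,$$
where $c'=\partial c/\partial z_j$ is again algebraic over $\Bbbk(B_j)$.

Apply Lemma 8.1 to the tower with top $B_j$, and base change $S$, so that each nonzero $c'$ becomes a monomial. Let $\eta$ be a local generator of $\Omega_{B_j/B_{j-1}}$. Then $c'dz_j=n\eta$, where $n$ is zero or a monomial.

The form $\theta$ is still regular and still maps to a generator of $\Omega_{S/B_j}$. So $\eta,\theta$ is a basis of $\Omega_{S/B_{j-1}}$, and
$$df=n\eta+m\theta.$$
After applying Lemma 2.1, one of $n,m$ divides the other at every point. Thus $f$ is good over $B_{j-1}$.

Proposition 5.1 and Lemma 8.1 now give log smooth maps $S'\to C\to B'_{j-1}$. With the lower levels, they form a tower on $(z_1,\dots,z_{j-1},z_{j+1},z_j)$. Propagate the sequence $S'\to S$ to the higher levels and to $X$. ∎

*Proof of Theorem C.* Give $X$ and $Y$ their toric boundaries. A basis of characters consists of monomials. After Lemma 2.1, it defines a log étale morphism to a power of $\mathbb P^1$, which is the top of a tower. By Proposition 8.2, all transcendence bases of $\Bbbk(X)$ and $\Bbbk(Y)$ are reachable.

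Choose a transcendence basis $z_1,\dots,z_r$ of $\Bbbk(Y)$ and extend it to one of $\Bbbk(X)$. After sequences, we have a log smooth map $X\to B_r$ and a log étale map $Y\to B_r^*$, where $B_\bullet$ and $B^*_\bullet$ are towers on $(z_1,\dots,z_r)$.

We claim that, after sequences, $B_j$ and $B_j^*$ admit birational log étale morphisms to a common base $A_j$. This is clear for $j=0$. Given it for $j$, propagate the sequences upward. Then $z_{j+1}$ is good on $B_{j+1}\sqcup B^*_{j+1}$ over $A_j$, and Proposition 5.1 produces $A_{j+1}$.

Propagating to $X$ and $Y$, we find that $X\to A_r$ is log smooth and $Y\to A_r$ is log étale. The ordinary case of Lemma 6.1 completes the proof. ∎

The toric hypothesis was used only to find one reachable transcendence basis on each of $X$ and $Y$. Theorem C therefore holds for all smooth projective varieties that have one.
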